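\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Singular instantons and the concordance of algebraic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

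\begin{document}

\begin{abstract}
We prove that algebraic knots are linearly independent in the smooth concordance group, answering a question posed by Rudolph in 1976. More generally, a nontrivial linear combination of algebraic knots with vanishing signature function cannot bound a nullhomologous disk in any definite 4-manifold with trivial first homology. The proof uses singular $SU(2)$ instantons of small energy to find flat connections on a concordance which pair one connected summand at each end. It then uses flat $U(3)$ connections to show that paired summands have the same signature function.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

In \cite{bs1,bs2}, Baldwin and Sivek extracted concordance invariants $\nu^\sharp$, $\tau^\sharp$ and $\epsilon^\sharp$ from instanton homology. Combining these with work of Nozaki, Sato, and Taniguchi \cite{nst} on the Chern--Simons filtration, they showed that the positive $1/n$-surgeries on a non-slice quasi-positive knot are linearly independent in the homology cobordism group. The model examples of such knots are the \emph{algebraic knots}, the links of irreducible singularities of complex plane curves. (We do not count the unknot as algebraic.) Rudolph \cite{rudolph} asked in 1976 whether these knots are themselves linearly independent in the smooth concordance group $\cC$. We show that they are.

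\begin{theorem} \label{thm:main}
The algebraic knots are linearly independent in $\cC$. That is, two connected sums of algebraic knots are smoothly concordant only if they have the same summands, with the same multiplicities.
\end{theorem}

The difficulty is visible in the example
\begin{equation} \label{eq:example}
T_{2,3;2,13} \,\#\, T_{2,15} \,\#\, {-T_{2,3;2,15}} \,\#\, {-T_{2,13}},
\end{equation}
where $T_{2,3;2,q}$ is the $(2,q)$-cable of the right-handed trefoil. Every cabling operation appears here once with each sign, so the signature function vanishes, as does $\tau^\sharp$. To prove Theorem~\ref{thm:main}, one must detect which cabling operations belong to the same summand.

\subsection{Definite 4-manifolds}

Given a closed, connected, oriented, smooth 4-manifold $Z$, a knot is \emph{H-slice} in $Z$ if it bounds a smooth nullhomologous disk in the complement of a ball in $Z$. We say that a signature function \emph{vanishes}, or that two of them \emph{agree}, if this is so away from finitely many points. The Levine--Tristram signature function of a slice knot vanishes, so Theorem~\ref{thm:main} is a consequence of the following.

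\begin{theorem} \label{thm:main-definite}
Let $K$ be a nontrivial linear combination of algebraic knots whose signature function vanishes. If $Z$ has definite intersection form (possibly of rank zero) and $H_1(Z;\Z)=0$, then $K$ is not H-slice in $Z$.
\end{theorem}

Cochran, Harvey, and Horn \cite{chh} call a knot \emph{$0$-bipolar} if it is H-slice in simply connected definite manifolds of both signs. These knots form a subgroup of $\cC$, and their signature functions vanish. We thus have:

\begin{corollary} \label{cor:bipolar}
The algebraic knots remain linearly independent modulo $0$-bipolar knots, and modulo knots which are smoothly slice in an integer homology ball.
\end{corollary}

\subsection{Earlier work}

Litherland \cite{litherland} used signatures to prove that torus knots are linearly independent. Livingston and Melvin \cite{lm} then found relations among algebraic knots in the algebraic concordance group. Hedden, Kirk, and Livingston \cite{hkl} used Casson--Gordon invariants \cite{cg} to show that \eqref{eq:example} is not slice, and proved the independence of an infinite family of $(2,q)$-cables. Conway, Kim, and Politarczyk \cite{ckp} treated iterated torus knots in which every winding number is the same prime power and the last cabling parameter is prime, subject to a coprimality condition. In a different direction, Miyazaki \cite{miyazaki} proved that nontrivial linear combinations of algebraic knots are not ribbon (see also Baker \cite{baker}), so Theorem~\ref{thm:main} confirms a prediction of the slice-ribbon conjecture.

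\begin{remark}
The independence results of \cite{litherland,hkl,ckp} hold in the topological category. Our argument requires a smooth concordance, and we do not settle the topological version of Rudolph's question.
\end{remark}

\subsection{Outline of the proof}

Suppose that two connected sums of algebraic knots are concordant. We study $SU(2)$ representations whose meridional holonomy lies just past the first jump of the signature function. Each summand then has at most one nonabelian representation. By counting instantons of very small energy, we find summands $K$ and $K'$, one at each end, such that an odd number of flat connections on the concordance are nonabelian on $K$ and $K'$ and on no other summand (Theorem~\ref{thm:odd-count}).

We would next like to compare twisted signatures at the two ends, in the manner of Casson and Gordon. Their method needs control of the twisted homology of the concordance, which we do not have. Instead, we regard our flat connections as the fixed points of a circle action on a moduli space of flat $U(3)$ connections. Their number being odd forces an inequality on twisted signatures (Proposition~\ref{prop:inequality}). This inequality implies that $K$ and $K'$ have the same signature function, and hence that $K=K'$.

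The use of a reducible instanton of small energy goes back to Fintushel and Stern \cite{fs} and Furuta \cite{furuta}, and the count $\delta$ in Section~\ref{sec:counting} is a low-energy part of a map studied by Donaldson \cite{donaldson} and Fr{\o}yshov \cite{froyshov}. The principle that matching Chern--Simons values force flat connections to extend over a cobordism is due to Daemi \cite{daemi} and Nozaki--Sato--Taniguchi \cite{nst}. It was developed for concordances in \cite{ds-clasp,imori,disst}; in particular, Imori showed that $SU(2)$ representations of a torus knot group extend over any concordance from that knot. Mares, Nozaki, and Taniguchi \cite{mnt} recently used such extensions to compare volumes across homology cobordisms. What we add is the isolation of a single summand at each end, and the $U(3)$ argument.

\subsection*{Organization}

In Section~\ref{sec:algebraic} we describe the signatures and $SU(2)$ representations of algebraic knots. In Section~\ref{sec:background} we review singular instantons and choose a holonomy parameter. We study the trace of a reducible surgery in Section~\ref{sec:trace}, and use it in Section~\ref{sec:counting} to count flat connections on a concordance. Section~\ref{sec:signatures} contains the twisted signature inequality, and in Section~\ref{sec:proof} we prove Theorem~\ref{thm:main-definite}.

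\section{Algebraic knots} \label{sec:algebraic}

In this section we collect the classical facts that we need. We write $M_K$ for the exterior of a knot $K$, with meridian $\mu$ and Seifert longitude $\lambda$, and $J_{p,q}$ for the cable of $J$ with winding number $p$.

The algebraic knots have the following recursive description \cite{en}. Set $N(U)=0$ for the unknot $U$. Then the algebraic knots are the cables $K=J_{p,q}$ in which $J$ is algebraic or unknotted, $p$ and $q$ are coprime, and
\begin{equation} \label{eq:algebraic}
2\leq p<q, \qquad q>p\cdot N(J);
\end{equation}
for such a knot we set $N(K)=pq$.

\subsection{Signatures}

For $x\in\R/\Z$, let $\sigma_K(x)$ be the Levine--Tristram signature of $K$ at $e^{2\pi ix}$, with the convention that $\sigma_{T_{2,3}}(\frac12)=-2$. This is an even function of $x$. For $K=J_{p,q}$ we have
\begin{equation} \label{eq:cabling}
\Delta_K(t)=\Delta_{T_{p,q}}(t)\Delta_J(t^p), \qquad \sigma_K(x)=\sigma_{T_{p,q}}(x)+\sigma_J(px).
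\end{equation}
The roots of $\Delta_{T_{p,q}}$ are simple, and are the numbers $e^{2\pi ik/pq}$ with $k$ divisible by neither $p$ nor $q$. The signature of $T_{p,q}$ jumps by $\pm2$ at each of them, and by $-2$ at the first; see \cite{litherland}.

\begin{lemma} \label{lem:signatures}
Let $K=J_{p,q}$ be algebraic, and let $N=N(K)$.
\begin{enumerate}
\item The roots of $\Delta_K(t)$ are roots of unity of order at most $N$, and those of $\Delta_J(t^p)$ have order less than $q$.
\item The function $\sigma_K$ equals $0$ on $(0,\frac1N)$, equals $-1$ at $\frac1N$, and equals $-2$ on $(\frac1N,\frac2N)$.
\item If $K'$ is algebraic and $\sigma_{K'}$ agrees with $\sigma_K$, then $K'=K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows by induction from \eqref{eq:algebraic} and \eqref{eq:cabling}. It implies that $\sigma_K=\sigma_{T_{p,q}}$ on $(0,\frac1q]=(0,\frac pN]$. This gives the second claim, since $\frac1N$ corresponds to a simple root.

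It also shows that the jumps of $\sigma_K$ in $(0,\frac pN]$ are exactly the points $\frac kN$ with $1\leq k<p$. Thus $\sigma_K$ determines $N$, as the reciprocal of its first jump, and $p$, as the least $k\geq1$ for which it does not jump at $\frac kN$. It therefore determines $q$, and then $\sigma_J$ by \eqref{eq:cabling}. Since $J$ is unknotted if and only if $\sigma_J$ has no jumps, the third claim follows by induction.
\end{proof}

\subsection{Representations}

For $K=J_{p,q}$ we write $M_K=C\cup M_J$, where the cable space $C$ is Seifert fibered over an annulus with one cone point of order $p$. Its regular fiber
\[ \phi=\mu^{pq}\lambda=\mu_J^q\lambda_J^p \]
is central in $\pi_1(C)$. This group is generated by $\phi$ together with elements $g$ and $y$ satisfying
\[ g^p\in\langle\phi\rangle, \qquad y\in\pi_1(\partial M_J), \qquad \mu=gy. \]
We say that an element of $SU(2)$ has \emph{parameter} $\alpha\in[0,\frac12]$ if its eigenvalues are $e^{\pm2\pi i\alpha}$. The parameter of a representation is that of the image of $\mu$.

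\begin{lemma} \label{lem:reps}
Let $K=J_{p,q}$ be algebraic, let $N=N(K)$, and let $\psi:\pi_1(M_K)\to SU(2)$ be a nonabelian representation with parameter $\alpha$.
\begin{enumerate}
\item We have $\psi(\lambda)=\pm\psi(\mu)^{-s}$ for some integer $s$ with $0<s\leq N$.
\item We have $\frac1{2N}<\alpha<\frac12-\frac1{2N}$.
\item If $\alpha\leq\frac1{2N-2}$, then $\psi$ is abelian on $M_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on the number of cabling operations. We may thus write $\psi(\lambda_J)=\pm\psi(\mu_J)^{-s'}$, where $s'=0$ if $\psi$ is abelian on $M_J$ and $0<s'\leq N(J)$ otherwise.

Suppose first that $\psi$ is abelian on $C$. It must then be nonabelian on $M_J$, and
\[ \psi(\mu_J)=\psi(\mu)^p, \qquad \psi(\lambda)=\psi(\lambda_J)^p. \]
We can take $s=p^2s'$, which is less than $N$ by \eqref{eq:algebraic}. By induction the distance from $p\alpha$ to $\frac12\Z$ exceeds $\frac{1}{2N(J)}$. So the distance from $\alpha$ to $\frac12\Z$ exceeds $\frac1{2pN(J)}\geq\frac1{2N-2}$, and all three claims hold.

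Now suppose that $\psi$ is nonabelian on $C$. Then $\psi(\phi)=\pm1$, so we can take $s=N$. We also have $\psi(\mu_J)^D=\pm1$, where $D=q-ps'$ is coprime to $p$ and satisfies $0<D\leq q$. The elements $\psi(g)$ and $\psi(y)$ do not commute, so their parameters
\[ u\in\tfrac1{2p}\Z, \qquad v\in\tfrac1{2D}\Z \]
lie in $(0,\frac12)$. By coprimality, each of $u\pm v$ has distance at least $\frac1{2pD}$ from $\frac12\Z$. The spherical triangle inequalities for $\mu=gy$ give
\[ |u-v|<\alpha<\tfrac12-\left|\tfrac12-u-v\right|, \]
so the distance from $\alpha$ to $\frac12\Z$ exceeds $\frac1{2pD}$. Finally $pD\leq N$, and $pD\leq N-1$ unless $s'=0$.
\end{proof}

A representation which is abelian on $M_J$ factors through the group of $T_{p,q}$. The nonabelian characters of that group form open arcs parametrized by $\alpha$, with one arc ending at each abelian character for which $\Delta_{T_{p,q}}(e^{4\pi i\alpha})=0$ and no other ends \cite{klassen}. Writing
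\[ \alpha_0=\frac1{2N}, \]
we conclude that for $\alpha_0<\alpha<\frac1{2N-2}$ the knot $K$ has exactly one nonabelian representation $\psi^K_\alpha$ with parameter $\alpha$, up to conjugacy. We choose these continuously in $\alpha$, with $\psi^K_\alpha(\mu)=\diag(e^{2\pi i\alpha},e^{-2\pi i\alpha})$, so that they extend to the abelian representation at $\alpha=\alpha_0$. By continuity,
\begin{equation} \label{eq:frozen}
\psi^K_\alpha(\phi)=-1, \qquad \psi^K_\alpha(\mu_J)\text{ has parameter }p\alpha_0=\tfrac1{2q}.
\end{equation}
It will be crucial that neither of these depends on $\alpha$.

Now fix $N$, and consider a connected sum of algebraic knots $K$ with $N(K)\leq N$. We call a summand \emph{maximal} if $N(K)=N$; repeated summands are regarded as distinct. For $\alpha_0<\alpha<\frac1{2N-2}$, a representation with parameter $\alpha$ is abelian on every summand which is not maximal. We define its \emph{support} to be the set of summands on which it is nonabelian. Up to conjugacy there is one representation $\theta$ with empty support, and one representation $a_K$ with support $\{K\}$ for each maximal summand $K$.

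A representation is \emph{nondegenerate} if the restriction $H^1(M;\ad)\to H^1(\mu;\ad)$ is injective, where $M$ is the knot exterior. We write $\C_\omega$ for the rank one local system with meridional holonomy $\omega$.

\begin{lemma} \label{lem:nondegenerate}
If $\omega=e^{4\pi i\alpha}$ is not a root of the Alexander polynomial of the connected sum, then $\theta$ and every $a_K$ are nondegenerate.
\end{lemma}

\begin{proof}
For $\theta$ this is immediate from $\ad\theta=\R\oplus\C_\omega$. For $a_K$, write the connected sum as $K\#R$. Its exterior is obtained from that of $T_{p,q}$ by replacing two solid tori with $M_J$ and $M_R$. On these pieces $\ad a_K$ is $\R\oplus\C_{e^{2\pi i/q}}$ and $\R\oplus\C_\omega$ respectively. Since $\Delta_J(e^{2\pi i/q})$ and $\Delta_R(\omega)$ are nonzero, the replacement does not change the twisted cohomology.

We may therefore assume that the knot is $T_{p,q}$. Since $\phi$ is central and $H^0(M;\ad)=0$, the group $H^1(M;\ad)$ is that of the quotient $\Z/p*\Z/q$. It is one-dimensional, spanned by the deformation which varies the angle between the axes of $g$ and $y$. This deformation changes the trace of $\mu=gy$ to first order.
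\end{proof}

\section{Singular instantons} \label{sec:background}

In this section we state the results from gauge theory that we will use, and then fix the parameters for the rest of the paper. All of our holonomy parameters are rational, so we need only ordinary instanton theory on orbifolds. We refer to \cite{km-embedded,km-knots} for singular instantons, to \cite{donaldson,mmr} for cylindrical ends, and to \cite{ds-equivariant,imori} for singular instantons with reducible limits.

\subsection{Background}

Let $Z$ be a compact, connected, oriented 4-manifold, and let $\Sigma\subset Z$ be a connected, oriented, properly embedded surface with exterior $Z^\circ$. Fix a rational $\alpha\in(0,\frac14)$ and a positive integer $\nu$ with $\nu\alpha\in\Z$. We make $Z$ an orbifold with cone angle $2\pi/\nu$ along $\Sigma$, and attach cylindrical ends.

A \emph{singular connection} is a unitary connection with fixed determinant on a rank two orbifold bundle whose isotropy along $\Sigma$ has eigenvalues $e^{\pm2\pi i\alpha}$. The determinant will be trivial except on the cobordism $X$ of Section~\ref{sec:trace}. Gauge transformations have determinant one, and the words \emph{flat} and \emph{instanton} refer to the traceless curvature $F^0_A$. The \emph{energy}
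\[ \kappa(A)=\frac1{8\pi^2}\int\tr(F^0_A\wedge F^0_A) \]
depends only on the topological type of $A$. For an instanton it is nonnegative, and is zero only if $A$ is flat.

A flat connection on an end is nondegenerate if its orbifold cohomology $H^1(\ad)$ vanishes; for knots in $S^3$ this is the condition of Lemma~\ref{lem:nondegenerate}. Given nondegenerate limits, we use exponentially weighted Sobolev spaces, and gauge transformations asymptotic to the stabilizers of the limits. We write $\ind(A)$ for the formal dimension of the moduli space of irreducible instantons. We will use the following facts.

\smallskip\noindent\textbf{(A) Topological types.} Singular connections with the same determinant and limits differ topologically by an instanton number $k$ and a monopole number $l$. These change $\kappa$ by $k+2\alpha l$ and $\ind$ by $8k+4l$, and they change the curvature integral of an eigenline bundle over $\Sigma$ by $\pm l$. So a topological type is determined by its limits, energy and index, and all flat connections with the same limits have the same type. When $Z$ is closed, the index depends on the underlying bundle and its reduction along $\Sigma$, but not on $\alpha$.

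\smallskip\noindent\textbf{(B) Flat connections.} At a flat connection with nondegenerate limits, the deformation complex has cohomology $H^0$, $H^1$ and $H^+$ of the orbifold $Z$ with adjoint coefficients \cite{aps}. Here $H^+$ is a maximal positive subspace for the intersection form. Suppose that $\mathcal F$ is a flat unitary orbifold bundle which is acyclic on the ends, and whose isotropy along $\Sigma$ does not have $1$ as an eigenvalue. Then its cohomology is that of $Z^\circ$, and the anti-self-duality complex twisted by $\mathcal F$ has complex index
\begin{equation} \label{eq:flat-index}
\dim H^1-\dim H^0-\dim H^+=-\tfrac12\big(\operatorname{rank}(\mathcal F)\,\chi(Z^\circ)+\sign(Z^\circ;\mathcal F)\big).
\end{equation}

\noindent\textbf{(C) Compactness.} A sequence of instantons of fixed type either has a convergent subsequence, or has a subsequence converging to an instanton on $Z$ together with bubbles and chains of non-flat instantons on the cylinders over the ends. Consecutive limits in such a chain lie in the same component of the space of flat connections. The total energy is conserved, and each bubble has positive energy in $\Z+2\alpha\Z$.

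\smallskip\noindent\textbf{(D) Transversality and gluing.} Arbitrarily small holonomy perturbations make the moduli spaces of irreducible instantons with nondegenerate limits regular. On a cylinder, we take these to vanish near the flat connections and to create no new critical points. Indices add under gluing, up to the dimension of the stabilizer of the intermediate limit. In a one-dimensional moduli space, one end arises from each broken instanton consisting of a regular index one trajectory on a cylinder and either
\begin{itemize}
\item a regular irreducible instanton of index zero on $Z$, meeting the trajectory at an irreducible flat connection; or
\item an isolated, unobstructed abelian instanton on $Z$, meeting the trajectory at $\theta$.
\end{itemize}

\subsection{The choice of holonomy parameter} \label{ssec:parameters}

From now on, $K_0$ and $K_1$ are nontrivial connected sums of algebraic knots whose signature functions agree. We suppose that $W$ is a negative definite cobordism from $S^3$ to $S^3$ with $H_1(W;\Z)=0$, and that $\Sigma\subset W$ is a smooth annulus from $K_0$ to $K_1$ which is zero in $H_2(W,\partial W;\Z)$. Then $H_1(W^\circ;\Z)\cong\Z$ is generated by a meridian, and
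\begin{equation} \label{eq:chi-plus-sigma}
\chi(W^\circ)+\sign(W^\circ)=0.
\end{equation}

Let $N$ be the largest value of $N(K)$ among the summands of $K_0$ and $K_1$. Lemma~\ref{lem:signatures}(2) shows that both knots have maximal summands. Let $r$ be the total number of summands, and choose a positive multiple $Q$ of $2N$ such that every root of $\Delta_{K_0}\Delta_{K_1}$ is a $Q$th root of unity. For a large integer $m\equiv-1\pmod N$, we set
\[ \varepsilon=\frac1{2Nm}, \qquad \alpha=\alpha_0+\varepsilon, \qquad \omega=e^{4\pi i\alpha}, \qquad \kappa_0=N\varepsilon^2=\frac1{4Nm^2}. \]
The point of this choice is that $2\alpha=\frac{m+1}{Nm}$ lies in $\frac1m\Z$, so that
\[ \Z+2\alpha\Z\subset\tfrac1m\Z, \]
while $\kappa_0$ is much smaller than $\frac1m$. We take $m$ so large that:
\begin{enumerate}
\item[(i)] $\alpha<\frac1{2N-2}$ and $2\varepsilon<\frac1Q$;
\item[(ii)] $(r+2)\kappa_0\leq\frac1m$;
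\item[(iii)] $H^1(W^\circ;\C_\omega)=0$;
\item[(iv)] for each maximal summand $J_{p,q}$, every non-flat instanton on $\R\times S^3_{q/p}(J)$ or $\R\times L(p,q)$, for either orientation and any determinant, has energy at least $2\kappa_0$.
\end{enumerate}
Condition (iii) excludes only finitely many $\omega$, because the Alexander module of $W^\circ$ is torsion. Condition (iv) can be achieved because the flat connections on a closed 3-manifold have finitely many Chern--Simons values. None of these conditions involves a metric, so we are free to take $\nu=4NmQ$. Note that (i) allows us to apply Lemma~\ref{lem:nondegenerate}.

\section{The trace of the cabling surgery} \label{sec:trace}

In this section we construct a cobordism carrying both an abelian instanton of energy $\kappa_0$ and a flat extension of $a_K$. Let $K\#R$ be a sum of some of the summands of $K_0$ or of $K_1$, where $K=J_{p,q}$ is maximal and $R$ may be the unknot.

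The torus $\partial M_K\subset M_{K\#R}$ bounds a solid torus in $S^3$ which contains $K\#R$. The curve $\phi\subset\partial M_K$ has linking number $N$ with $K\#R$, and the torus gives it framing $N$. Surgery on $\phi$ with this framing compresses the torus, and produces the connected sum of $S^3_N(K)$ with the pair $(S^3,R)$. Moreover,
\[ S^3_N(K)\cong Y_1\#Y_2, \qquad Y_1=S^3_{q/p}(J), \quad Y_2=L(p,q) \]
by \cite[Corollary~7.3]{gordon}. We attach two 3-handles to the trace of this surgery to separate the three summands, and reverse its orientation. The result is a cobordism
\[ (X,S):\ Y_1\sqcup Y_2\sqcup(S^3,R)\longrightarrow(S^3,K\#R), \]
where $S$ is the annulus $[0,1]\times(K\#R)$. The manifold $X$ is simply connected, and $H_2(X;\Z)\cong\Z$ has a generator $F$ with
\[ F\cdot F=-N, \qquad F\cdot S=N. \]

We use singular connections on $X$ whose determinant has degree $-1$ on $F$. The flat ones correspond to representations
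\begin{equation} \label{eq:flat-on-X}
\psi:\pi_1(M_{K\#R})\to SU(2) \quad\text{with parameter $\alpha$ and }\psi(\phi)=-1.
\end{equation}
Since $b_1(X)=b^+(X)=0$, there is one abelian instanton for each odd integer $j$. Its adjoint bundle is $\R\oplus\cL$, where the smooth line bundle underlying $\cL$ has degree $j$ on $F$. The curvature class of $\cL$ takes the value $2N\alpha+j$ on $F$, so the energy is
\begin{equation} \label{eq:abelian-energy}
\frac{(2N\alpha+j)^2}{4N}.
\end{equation}
Let $\Theta_\alpha$ be the abelian instanton with $j=-1$. It has energy $\kappa_0$, and all of the others have larger energy. The analogous connection $\Theta_{\alpha_0}$ is flat.

The limits $\theta_1$ and $\theta_2$ of $\Theta_\alpha$ on $Y_1$ and $Y_2$ do not depend on $\alpha$, since these are rational homology spheres which $S$ does not meet. Setting $\alpha=\alpha_0$, we see that $\cL$ restricts to faithful characters of $H_1(Y_1)\cong\Z/q$ and $H_1(Y_2)\cong\Z/p$. As $\Delta_J$ has no roots of order $q$, and $\pi_1(Y_2)$ is finite, both $\theta_1$ and $\theta_2$ are nondegenerate.

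By \eqref{eq:frozen}, any representation whose support contains $K$ satisfies \eqref{eq:flat-on-X}, and so extends flatly over $X$. Its limits on $Y_1$ and $Y_2$ depend only on $\psi^K_\alpha$. They vary continuously with $\alpha$ and equal $\theta_1$ and $\theta_2$ at $\alpha_0$, so by nondegeneracy they equal $\theta_1$ and $\theta_2$ throughout. Its limit on $(S^3,R)$ is its restriction to $M_R$.

\begin{proposition} \label{prop:energy}
Let $A$ be a singular connection on the cylinder over a sum of some of the summands of $K_0$ or of $K_1$. If its limits at $-\infty$ and $+\infty$ have supports $I$ and $I'$, then
\[ \kappa(A)\equiv(|I|-|I'|)\kappa_0 \pmod{\tfrac1m\Z}. \]
\end{proposition}

\begin{proof}
For a flat connection $\psi$, let $\operatorname{cs}(\psi)\in\R/\frac1m\Z$ be the energy of any connection on the cylinder from $\psi$ to $\theta$; this is well defined by (A). We must show that $\operatorname{cs}(\psi)=|I|\kappa_0$, where $I$ is the support of $\psi$. This is clear when $I$ is empty.

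Otherwise, we pick $K\in I$ and extend $\psi$ flatly over the corresponding $X$. Attach to this extension a path from $\theta$ to $\psi|_{M_R}$ on the incoming singular end, and a path from $\psi$ to $\theta$ on the outgoing end. The result has the same determinant and limits as $\Theta_\alpha$, so (A) gives
\[ \operatorname{cs}(\psi)-\operatorname{cs}(\psi|_{M_R})=\kappa_0. \]
The claim follows by induction on $|I|$.
\end{proof}

\begin{lemma} \label{lem:flat-on-X}
There is exactly one flat connection on $X$ with limit $\theta$ on $(S^3,R)$. It has limit $a_K$ on $(S^3,K\#R)$, and is regular of index zero.
\end{lemma}

\begin{proof}
A representation as in \eqref{eq:flat-on-X} cannot be abelian on $M_K$, because $e^{2\pi iN\alpha}\neq-1$. If it is abelian on $M_R$, then it must therefore be $a_K$.

We compute the orbifold homology of $X$ with coefficients in $\ad a_K$. The fundamental group of the outgoing end surjects onto that of $X$, so $H_0$ and $H_1$ vanish by Lemma~\ref{lem:nondegenerate}. Each of the three incoming ends has one-dimensional $H_0$, and the outgoing end has $H_0=0$. Thus $H_1(X,\partial X)\cong\R^3$, and so $\dim H_3=3$ by duality. Since $X$ is built from a product with one 2-handle and two 3-handles, the twisted Euler characteristic is $3(1-2)=-3$. It follows that $H_2=0$, and we apply (B).
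\end{proof}

\begin{proposition} \label{prop:index}
The $\cL$-component of the deformation complex of $\Theta_\alpha$ has complex index $1$. In particular, $\ind(\Theta_\alpha)=1$.
\end{proposition}

\begin{proof}
Let $d$ be the complex index in question. Cap off the two singular ends of $X$ with 4-balls containing pushed-in Seifert surfaces, and call the resulting manifold $\hat X$. The bundle $\cL$ extends flatly over the caps. The exterior of a pushed-in Seifert surface for a knot has twisted signature equal to the Levine--Tristram signature, even at roots of the Alexander polynomial \cite{viro}. The cap on the outgoing end has the reversed orientation, so the caps together contribute
\[ \sigma_R-\sigma_{K\#R}=-\sigma_K \]
to the twisted signature. Let $c$ be the total Euler characteristic of their exteriors. By \eqref{eq:flat-index} and additivity, the index of $\cL$ on $\hat X$ is
\begin{equation} \label{eq:index-alpha}
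d-\tfrac12\big(c-\sigma_K(2\alpha)\big).
\end{equation}

This index does not change when we replace $\alpha$ with $\alpha_0$. Indeed, the limits on $Y_1$ and $Y_2$ are fixed and nondegenerate, so we may fill in these ends once and for all and apply the last sentence of (A). At $\alpha_0$ the bundle $\cL$ is flat on all of $\hat X$. Twisted signatures add when we glue along knot exteriors, since their boundary tori are acyclic. So \eqref{eq:flat-index} says that the index is also
\begin{equation} \label{eq:index-alpha0}
-\tfrac12\big(\chi(X^\circ)+\sign(X^\circ;\cL)+c-\sigma_K(2\alpha_0)\big).
\end{equation}

We have $\chi(X^\circ)=1-2=-1$, and we claim that $\sign(X^\circ;\cL)=0$. The sphere obtained by compressing $\partial M_K$ along $\phi$ crosses the 2-handle twice, with total twisted coefficient a unit multiple of $1-e^{2\pi i/N}\neq0$. So $H_2(X^\circ;\cL)$ is spanned by this sphere and by classes from the outgoing boundary. The sphere has trivial normal bundle and is disjoint from that boundary, so the intersection form vanishes. Comparing \eqref{eq:index-alpha} with \eqref{eq:index-alpha0} and using Lemma~\ref{lem:signatures}(2), we get
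\[ d=\tfrac12\big(1+\sigma_K(2\alpha_0)-\sigma_K(2\alpha)\big)=\tfrac12(1-1+2)=1. \]
The remaining component of the deformation complex has $H^1=H^+=0$ and $\dim H^0=1$, so $\ind(\Theta_\alpha)=2d-1=1$.
\end{proof}

\section{Counting flat connections on a concordance} \label{sec:counting}

Let $K$ and $K'$ be maximal summands of $K_0$ and $K_1$ respectively. The flat connections on $(W,\Sigma)$ with limits $a_K$ and $a_{K'}$ are irreducible and form a compact set. By (A) they all have the same topological type, and they are all of the instantons of that type. If there are any, and if their index is zero, then we define
\[ n(K,K')\in\Z/2\Z \]
to be the mod $2$ degree of the Fredholm section $A\mapsto F^+_A$ on the configuration space of this type. That is, we count its zeros after a small generic perturbation. In all other cases we set $n(K,K')=0$. The aim of this section is the following.

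\begin{theorem} \label{thm:odd-count}
For each maximal summand $K$ of $K_0$, there is a maximal summand $K'$ of $K_1$ such that $n(K,K')=1$.
\end{theorem}

Throughout this section we use small perturbations as in (D). We first describe how instantons of energy $\kappa_0$ can degenerate.

\begin{lemma} \label{lem:breaking}
A divergent sequence of instantons of energy $\kappa_0$ and fixed type on $X$ or $W$ has a subsequence whose limit has no bubbles and exactly two pieces. One is an instanton of energy zero on the cobordism. The other is a trajectory of energy $\kappa_0$ on a singular end, along which the size of the support drops by one.
\end{lemma}

\begin{proof}
We apply (C). Each bubble has energy at least $\frac1m\geq2\kappa_0$, and each trajectory on $Y_1$ or $Y_2$ has energy at least $2\kappa_0$ by (iv). By Proposition~\ref{prop:energy} and (ii), a trajectory on a singular end has energy at least $2\kappa_0$ unless the size of the support drops by one and the energy is exactly $\kappa_0$. The piece on the cobordism has energy greater than $-\kappa_0$, provided that the perturbation is small. As the total energy is $\kappa_0$, the lemma follows.
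\end{proof}

The same estimates show that trajectories of energy $\kappa_0$ on a cylinder cannot break or bubble. Thus there are finitely many trajectories from $a_K$ to $\theta$ of energy $\kappa_0$ and index one, up to translation. Let $\delta(K)\in\Z/2\Z$ be their number.

\begin{proposition} \label{prop:delta}
We have $\delta(K)=1$ for every maximal summand $K$ of $K_0$.
\end{proposition}

\begin{proof}
Write $K_0=K\#R$, and let $\cM$ be the moduli space of instantons on $X$ with the topological type of $\Theta_\alpha$. By \eqref{eq:abelian-energy}, it contains exactly one reducible. By Proposition~\ref{prop:index}, the irreducible part of $\cM$ is a 1-manifold, and a neighborhood of the reducible is modeled on the zero set of a $U(1)$-equivariant map $\C^{e+1}\to\C^e$ modulo $U(1)$. After a small perturbation near the reducible, we may assume that this map has surjective derivative. The neighborhood is then $\C/U(1)$, so the reducible accounts for one end of the 1-manifold.

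The other ends are described by Lemma~\ref{lem:breaking}. The trajectory cannot lie on the incoming end $(S^3,R)$, since it would begin at $\theta$, whose support is empty. It therefore lies on the outgoing end, and finishes at $\theta$. The piece on $X$ has energy zero and limit $\theta$ on $(S^3,R)$. By Lemma~\ref{lem:flat-on-X} there is exactly one such instanton, even after a small perturbation; it is regular of index zero and has limit $a_K$. The trajectory thus runs from $a_K$ to $\theta$ and has index one.

Conversely, every trajectory counted by $\delta(K)$ glues to this instanton to give an end of $\cM$, by (A) and (D). The number of ends is even, so $1+\delta(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd-count}]
Since $H_1(W^\circ;\Z)\cong\Z$, there is a unique abelian flat connection $\Theta_W$ on $(W,\Sigma)$. We have
\[ \sign(W^\circ;\C_\omega)-\sign(W^\circ)=\sigma_{K_1}(2\alpha)-\sigma_{K_0}(2\alpha)=0, \]
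so the $\C_\omega$-component of its deformation complex has index zero by \eqref{eq:flat-index} and \eqref{eq:chi-plus-sigma}. This component has $H^0=H^1=0$ by (iii), and hence $H^+=0$. Since also $b_1(W)=b^+(W)=0$, the connection $\Theta_W$ is isolated and unobstructed. It persists under small perturbations as the only reducible instanton of energy zero.

Let $\cM$ be the moduli space of instantons on $W$ from $a_K$ to $\theta$ with energy $\kappa_0$ and index one. This is a 1-manifold, whose ends are described by Lemma~\ref{lem:breaking}. By regularity, the trajectory in such a limit has index at least one, and an irreducible piece on $W$ has index at least zero.

Suppose that the trajectory lies on the incoming end, so that it runs from $a_K$ to $\theta$. The stabilizer of $\theta$ is one-dimensional, so if the piece on $W$ were irreducible then the total index would be at least two. That piece is therefore $\Theta_W$, and the trajectory has index one. There are $\delta(K)$ such ends, mod $2$.

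If instead the trajectory lies on the outgoing end, then it runs from some $a_{K'}$ to $\theta$ and has index one. The piece on $W$ runs from $a_K$ to $a_{K'}$, with energy zero and index zero. For small perturbations these pieces lie near the flat connections, and their number is $n(K,K')$ mod $2$. Counting all of the ends gives
\[ \delta(K)=\sum_{K'}n(K,K')\,\delta(K'), \]
and the left side is $1$ by Proposition~\ref{prop:delta}.
\end{proof}

\section{Twisted signatures} \label{sec:signatures}

In this section we compute certain twisted signatures of $W^\circ$, and then show that they are constrained whenever $n(K,K')=1$. We write
\[ K_0=K\#R, \qquad K_1=K'\#R', \qquad f=\sigma_{K'}-\sigma_K, \]
where $K$ and $K'$ are maximal. Since $\sigma_{K_0}$ and $\sigma_{K_1}$ agree, we have $\sigma_{R'}-\sigma_R=-f$ away from $\frac1Q\Z$.

Let $L_x$ be the flat line bundle on $W^\circ$ with meridional holonomy $e^{2\pi ix}$. We say that $x$ is \emph{admissible} if $\nu x\in\Z$ and none of $x$, $x+\alpha$, $x-\alpha$ lies in $\frac1Q\Z$. Since $\alpha_0\in\frac1Q\Z$, neither of $x\pm\alpha_0$ lies in $\frac1Q\Z$ in this case.

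\begin{proposition} \label{prop:signature}
Let $A$ be a flat connection on $(W,\Sigma)$ with limits $a_K$ and $a_{K'}$, and let $x$ be admissible. Then $A\otimes L_x$ is acyclic on $M_{K_0}$ and $M_{K_1}$, and $\sign(W^\circ;A\otimes L_x)-2\sign(W^\circ)$ is equal to
\begin{equation} \label{eq:defect}
\rho(x):=f(x+\alpha_0)-f(x+\alpha)+f(x-\alpha_0)-f(x-\alpha).
\end{equation}
\end{proposition}

\begin{proof}
We first claim that $\psi^K_\beta\otimes L_x$ is acyclic on $M_K$ and on $\partial M_K$ for every $\beta\in[\alpha_0,\alpha]$. By \eqref{eq:frozen}, the central element $\phi$ acts as the scalar $-e^{2\pi iNx}$, which is not $1$. So the cable space and both of its boundary tori are acyclic. On $M_J$ the representation is abelian, and by \eqref{eq:frozen} the eigenvalues of $\mu_J$ are $e^{2\pi ip(x\pm\alpha_0)}$. These are neither $1$ nor roots of $\Delta_J$, so $M_J$ is acyclic as well, proving the claim. The same holds for $K'$. On $M_R$ and $M_{R'}$ the connection $A\otimes L_x$ is abelian, with meridional eigenvalues $e^{2\pi i(x\pm\alpha)}$, and is likewise acyclic. The acyclicity of $M_{K_0}$ and $M_{K_1}$ now follows from the Mayer--Vietoris sequence.

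The difference of signatures in the statement is the Atiyah--Patodi--Singer $\rho$-invariant \cite{aps} of $\partial W^\circ=M_{K_1}\cup-M_{K_0}$. We use two properties of this invariant.

First, it is constant along a path of acyclic unitary representations of a 3-manifold group. Indeed, there is no spectral flow along such a path, and the Chern--Weil form of a path of flat connections vanishes.

Second, suppose that we replace a neighborhood of a curve $\gamma$ by the exterior of a knot $P$, identifying the meridian of $P$ with $\gamma$ and extending the representation abelianly. If $\gamma$ has eigenvalues $e^{2\pi ix_j}\neq1$, then the $\rho$-invariant changes by $\sum_j\sigma_P(x_j)$. To see this, take a 4-manifold with boundary $S^3_0(P)$ whose first homology is $\Z$, generated by the meridian, and glue it on along neighborhoods of $\gamma$ and a meridian of $P$. The twisted and untwisted signatures both add, since the gluing region is acyclic in the first case and its $H_1$ injects in the second.

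Now $\partial W^\circ$ is obtained from $Y=M_{K'}\cup-M_K$ by two such replacements along meridians, using $R'$ and the mirror of $R$. Together these contribute
\[ -f(x+\alpha)-f(x-\alpha). \]
The representation $A$ restricts on the two halves of $Y$ to $\psi^K_\alpha$ and to a conjugate of $\psi^{K'}_\alpha$ by a diagonal matrix. For every $\beta\in[\alpha_0,\alpha]$, the representations $\psi^K_\beta$ and $\psi^{K'}_\beta$ agree on the boundary torus, because both send $\mu^N\lambda$ to $-1$. Keeping the diagonal matrix fixed and tensoring with $L_x$, we obtain a path of acyclic representations of $\pi_1(Y)$. So the $\rho$-invariant of $Y$ can be computed at $\beta=\alpha_0$, where the representation is abelian. Since $Y$ is obtained from $S^1\times S^2$ by replacements using $K'$ and the mirror of $K$, it equals
\[ f(x+\alpha_0)+f(x-\alpha_0). \qedhere \]
\end{proof}

If we knew that $A\otimes L_x$ were acyclic on $W^\circ$, then we could conclude that $\rho(x)=0$. We have no such information, and the following standard localization argument will take its place.

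\begin{lemma} \label{lem:localization}
Let $U(1)$ act smoothly on a Hilbert manifold $\cB$, freely away from the fixed locus $\cB_0$. Let $s$ be an equivariant Fredholm section of a Hilbert bundle over $\cB$, with compact zero set. Suppose that along $\cB_0$ the tangent bundle and the Hilbert bundle have only weights $0$ and $1$. Suppose also that at each zero in $\cB_0$, the weight $0$ part of the derivative of $s$ has index zero, and the weight $1$ part has complex index $d\geq1$. Then $s|_{\cB_0}$, as a section of the weight $0$ subbundle, has even degree.
\end{lemma}

\begin{proof}
Fredholm maps are locally proper, so the zero set stays compact under small perturbations supported near it. We first perturb $s$ equivariantly so that $s|_{\cB_0}$ is transverse to zero, with zeros $z_1,\dots,z_n$. Near each $z_i$ we then add a small complex linear map of finite rank, multiplied by an invariant cutoff function, to make the weight $1$ part of the derivative surjective. The zero set near $z_i$ is now modeled on $\C^d$. Finally, we achieve transversality elsewhere by perturbing on the quotient of the free locus.

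Remove an invariant ball around each $z_i$ from the zero set, and divide by $U(1)$. The result is a compact $(2d-1)$-manifold whose boundary consists of $n$ copies of $\CP^{d-1}$. It carries a circle bundle which restricts to the Hopf bundle on each of them. Evaluating $c_1^{d-1}$ on the boundary mod $2$ shows that $n$ is even.
\end{proof}

\begin{proposition} \label{prop:inequality}
If $n(K,K')=1$, then $\rho(x)\geq0$ for every admissible $x$.
\end{proposition}

\begin{proof}
By hypothesis there is a flat connection with limits $a_K$ and $a_{K'}$; let $E$ be its orbifold bundle. Since $\nu x\in\Z$, the line bundle $L=L_{-x}$ extends over the orbifold $W$. We consider unitary connections on the rank three bundle $E\oplus L$ which induce the flat connection on its determinant $L$, and which have limits $a_K\oplus L$ and $a_{K'}\oplus L$. The adjoint bundle splits as
\begin{equation} \label{eq:su3}
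\mathfrak{su}(E\oplus L)=\mathfrak{su}(E)\oplus\R\oplus(E\otimes L_x).
\end{equation}
Both limits are therefore nondegenerate, by Lemma~\ref{lem:nondegenerate} and Proposition~\ref{prop:signature}. Each has stabilizer
\[ \Gamma=\{\diag(u,u,u^{-2})\mid u\in U(1)\}\subset SU(3). \]

Let $\cB$ be the quotient of this space of connections by those determinant one gauge transformations which are asymptotic to $1$ on the incoming end and to an element of $\Gamma$ on the outgoing end. This group acts freely, so $\cB$ is a Hilbert manifold. The circle $\Gamma/(\Z/3)$ acts on $\cB$. The stabilizer of a connection embeds in $\Gamma$, and if it contains a noncentral element then the connection splits into summands of ranks two and one and is fixed by the whole circle. Hence the action is free away from its fixed locus. Along that locus, it has weight $0$ on the first two summands of \eqref{eq:su3} and weight $1$ on the third.

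The self-dual part of the curvature is an equivariant Fredholm section over $\cB$. Our bundle carries a flat connection, so it has energy zero, and every zero of this section is flat. The zero set is thus compact, since the space of $U(3)$ representations of $\pi_1(W^\circ)$ is compact.

A fixed zero has the form $A\oplus L'$, with $A$ and $L'$ flat. The line bundle $L'$ has the same meridional holonomy as $L$, so $L'=L$. Then $A$ is a flat $SU(2)$ connection with limits $a_K$ and $a_{K'}$. Conversely, by (A), each gauge equivalence class of such $A$ gives exactly one fixed zero. Near these zeros, the equation on the fixed locus is the product of the $SU(2)$ instanton equation and a linear equation for $L'$. The latter is invertible modulo gauge, because $b_1(W)=b^+(W)=0$. So the equation on the fixed locus has index zero, and its mod $2$ degree is $n(K,K')=1$.

At a fixed zero, the weight $1$ part of the derivative is the anti-self-duality complex twisted by $A\otimes L_x$. By \eqref{eq:flat-index}, \eqref{eq:chi-plus-sigma}, and Proposition~\ref{prop:signature}, its complex index is
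\[ d=-\tfrac12\big(2\chi(W^\circ)+2\sign(W^\circ)+\rho(x)\big)=-\tfrac12\rho(x). \]
Lemma~\ref{lem:localization} now says that $d\leq0$.
\end{proof}

\section{Linear independence} \label{sec:proof}

We can now identify the summands which are paired by Theorem~\ref{thm:odd-count}.

\begin{proposition} \label{prop:same-summand}
If $n(K,K')=1$, then $K$ and $K'$ are isotopic.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:signatures}(3), it suffices to show that $f=\sigma_{K'}-\sigma_K$ vanishes. This function is zero near $0$ and is locally constant away from $\frac1Q\Z$. If it does not vanish, then it jumps somewhere. Since $f$ is even, its jumps at $y$ and $-y$ have opposite signs, so there is some $y\in\frac1Q\Z$ with
\[ f(y^+)>f(y^-). \]

We take $x=y-\alpha_0-\frac\varepsilon2$, so that $\nu x\in\Z$ and
\begin{align*}
x+\alpha_0&=y-\tfrac\varepsilon2, & x+\alpha&=y+\tfrac\varepsilon2, \\
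x-\alpha_0&=y-2\alpha_0-\tfrac\varepsilon2, & x-\alpha&=y-2\alpha_0-\tfrac{3\varepsilon}2.
\end{align*}
Since $\alpha_0\in\frac1Q\Z$ and $2\varepsilon<\frac1Q$, this $x$ is admissible. The two points in the second row lie in the same component of the complement of $\frac1Q\Z$, while those in the first row lie in the two components adjacent to $y$. Thus \eqref{eq:defect} becomes
\[ \rho(x)=f(y^-)-f(y^+)<0, \]
contradicting Proposition~\ref{prop:inequality}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-definite}]
Suppose that a nontrivial linear combination of algebraic knots has vanishing signature function and is H-slice in $Z$. After taking mirrors if necessary, we may assume that $Z$ is negative definite. Being H-slice in $Z$ depends only on the concordance class, so we can write the combination as
\[ K_1\#{-K_0}, \]
where $K_0$ and $K_1$ are connected sums of algebraic knots with no summand in common. Their signature functions agree, and they are not both trivial, so by Lemma~\ref{lem:signatures}(2) neither of them is trivial.

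Form the boundary connected sum of the slice disk with the product concordance $[0,1]\times K_0$, and follow this with a concordance from $K_1\#{-K_0}\#K_0$ to $K_1$. The result is a nullhomologous annulus from $K_0$ to $K_1$ in
\[ W=([0,1]\times S^3)\#Z. \]
We are now in the setting of Section~\ref{ssec:parameters}. Let $K$ be a maximal summand of $K_0$. Theorem~\ref{thm:odd-count} provides a summand $K'$ of $K_1$ with $n(K,K')=1$, and Proposition~\ref{prop:same-summand} says that $K'=K$. This contradicts the assumption that $K_0$ and $K_1$ have no summand in common.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:bipolar}]
A knot which is slice in a homology ball with boundary $S^3$ has vanishing signature function, and is H-slice in a homology 4-sphere. A $0$-bipolar knot also has vanishing signature function \cite{chh}, and is H-slice in a simply connected definite 4-manifold by definition. In either case, Theorem~\ref{thm:main-definite} says that the knot is not concordant to a nontrivial linear combination of algebraic knots.
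\end{proof}

\end{document}
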